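\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\Cl}{\mathbb{C}}
\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ss}{\mathscr{S}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\mf}{\mathsf{e}}
\newcommand{\Pf}{\mathrm{Pf}}

\newtheorem{theorem}{Theorem}[section]
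\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf On the Conformal Net of an Interacting Factorizing S-Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The even sector of the model built from the $SU(3)_2$ homogeneous sine-Gordon S-matrix, restricted to a light ray, is shown to be equivalent to the rational conformal net of central charge $6/5$ predicted by the thermodynamic Bethe ansatz. In particular, a non-constant factorizing S-matrix can give rise to a standard half-sided modular inclusion.
\end{abstract}

\noindent{\small{\bf Keywords:} integrable models, conformal nets, half-sided modular inclusions, form factors}

\section{Factorizing S-matrices and their light ray algebras}

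A factorizing S-matrix determines a von Neumann algebra of observables in a wedge of two-dimensional Minkowski space, and in many cases this algebra is known to contain observables localized in sufficiently large double cones \cite{Lechner08,AL}. The S-matrices of physical interest are also expected to determine a conformal field theory, of which the massive model is a perturbation. In practice this theory is identified by the thermodynamic Bethe ansatz, or by evaluating the first terms of a form factor series. Neither method proves that it is present in the constructed model.

The expectation has a precise operator-algebraic form. Translating the wedge algebra along its edge produces a half-sided modular inclusion, and such inclusions also describe the chiral components of the short distance limit \cite{BLM}. If the vacuum is cyclic for the relative commutant, the inclusion defines a M\"obius covariant net on the circle \cite{GLW}. The problem is to decide whether this happens, and to identify the net. It was solved in \cite{BLM} for the two constant scattering functions, which lead to free fields. The later results that we know are negative: the relative commutant is trivial for inclusions coming from free probability \cite{LTU}, warped convolutions \cite{LS}, and twists of norm less than one \cite{CL}. As far as we are aware, no non-constant S-matrix has been shown to admit a single non-trivial observable in a light ray interval, see \cite{BT2} and \cite[Sect.~2]{LS} for discussions of the question. Modular nuclearity is of no help here because half-sided inclusions are never split. The convergence theorem for sinh-Gordon form factor series \cite{Kozlowski} uses the damping at spacelike distances, which is absent on a light ray.

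In this letter we solve the problem for the $SU(3)_2$ homogeneous sine-Gordon model \cite{MF}, for all values of its masses and its resonance parameter. The Bethe ansatz predicts the central charge $6/5$ for this model \cite{CFKM}, and the form factor sum up to six particles gives $1.199$ \cite{CFK}. We construct local fields on the light ray (Section~\ref{section:field}) and prove that they generate exactly the predicted theory (Section~\ref{section:identification}). Consequences for the massive model are drawn in Section~\ref{section:massive}.

Our starting point is the idea of Lechner, Schlemmer and Tanimoto \cite{LST} that a deformed field is an undeformed field in one factor of a tensor product, conjugated by an S-matrix, and that Takesaki's theorem turns such identities between generators into equivalences of Borchers triples. We apply it to the tensor product of two particle species, in the twisted form developed in \cite{Tanimoto1,BT1,Tanimoto2}. This reduces locality to a computation with free fermions, and it yields the completeness of the local fields. The root of the scattering function used in \cite{LST} reappears as the phase of the two-particle form factor.

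\begin{definition}
A one-dimensional Borchers triple $(\M,T,\Om)$ is given by a von Neumann algebra $\M$, a unitary group $T(x)=e^{ixP}$ with $P\geq0$, and a $T$-invariant unit vector $\Om$ which is cyclic and separating for $\M$, such that $\M(x):=T(x)\M T(x)^*\subset\M$ for $x\geq0$. It is standard if $\Om$ is cyclic for $\M\cap\M(1)'$. We write $\cong$ for unitary equivalence of triples, and $\om$ for the state given by $\Om$.
\end{definition}

We use Takesaki's theorem \cite[Thm.~IX.4.2]{Takesaki} in the following form. Two subalgebras of $\M$ which are invariant under the modular group of $(\M,\Om)$ and generate the same closed subspace from $\Om$ are equal.

Let $\Hil_0$ be the Fermi Fock space over $L^2(\Rl_+,dp)$, with parity operator $Z$. Put $\psi_0(p):=a^\dagger(p)$ for $p>0$ and $\psi_0(p):=a(-p)$ for $p<0$. The operators $\psi_0(h):=\int h(p)\psi_0(p)\,dp$, $h\in L^2(\Rl)$, are bounded, with $\{\psi_0(h),\psi_0(h')\}=\int h(-p)h'(p)\,dp$. Let $H_\pm\subset L^2(\Rl)$ be the Hardy spaces of the upper and lower half plane, and $\R_\pm:=\psi_0(H_\pm)''$. The Fock vacuum is cyclic and separating for $\R_\pm$, the modular groups are the dilations, with opposite orientations, and $\R_\pm'=\{\psi_0(h)Z:h\in H_\mp\}''$ \cite{Wassermann,BJL}.

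The model lives on $\Hil:=\Hil_0\ot\Hil_0$, with vacuum $\Om$, fields $\psi:=\psi_0\ot1$, $\chi:=1\ot\psi_0$, and parities $Z_1:=Z\ot1$, $Z_2:=1\ot Z$. Vectors have wave functions $\Phi_{r,l}(\bp,\bq)$ with $\bp\in\Rl_+^r$, $\bq\in\Rl_+^l$. Fix $\kappa_1,\kappa_2>0$ and define multiplication operators
\begin{align}
	S:=\prod_{i,j}\varphi(p_iq_j),\quad \varphi(s):=\frac{1+is}{1-is},
	\qquad
	I:=\sum_j q_j,\qquad
	P:=\kappa_1\sum_i\frac1{p_i}+\kappa_2I .
\end{align}
We put $T(x):=e^{ixP}$ and $[D(\la)\Phi]_{r,l}(\bp,\bq):=\la^{(l-r)/2}\Phi_{r,l}(\bp/\la,\la\bq)$. Then $D(\la)T(x)D(\la)^*=T(\la x)$, and $S$ commutes with $T$ and $D$. The deformed fields are $\hat\psi(h):=S\psi(h)S^*$ and $\hat\chi(h):=S\chi(h)S^*$. Regarding $\Phi$ as an $\Hil_0$-valued function of $\bq$, we have
\begin{align}\label{eq:fibre}
	[\hat\psi(h)\Phi](\bq)=\psi_0(\varphi_\bq h)\,\Phi(\bq),
	\qquad
	\varphi_\bq(p):=\prod_j\varphi(pq_j),
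\end{align}
and likewise for $\hat\chi$. The function $\varphi_\bq$ is inner on the upper half plane. The wedge algebra is
\begin{align}
	\NN:=(\R_-\ot1)\vee S(1\ot\R_+)S^* .
\end{align}
Given masses $m_1,m_2$, introduce rapidities by $\kappa_1/p=m_1e^{\te_1}$ and $\kappa_2q=m_2e^{\te_2}$. The creation parts of $\psi$ and $\hat\chi$ then obey Zamolodchikov relations with the amplitude $-1$ for equal species and
\begin{align}\label{eq:HSG}
	\varphi(pq)=-\tanh\tfrac12\big(\te_2-\te_1+\sigma_0-\tfrac{i\pi}2\big),
	\qquad
	e^{\sigma_0}:=\frac{\kappa_1m_2}{\kappa_2m_1},
\end{align}
for different species. This is the $SU(3)_2$ S-matrix with resonance parameter $\sigma_0$ \cite{CFK}, and $P$ is a light cone component of the momentum.

\begin{proposition}\label{prop:duality}
$(\NN,T,\Om)$ is a Borchers triple whose modular group is the group of dilations $D$, and $\NN'=S(\R_-'\ot1)S^*\vee(1\ot\R_+')$.
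\end{proposition}

This is a variant of results in \cite{Tanimoto1,BT1}. We include the short argument.

\begin{proof}
For $x\geq0$, multiplication by $e^{ix\kappa_1/p}$ preserves $H_-$ and multiplication by $e^{ix\kappa_2q}$ preserves $H_+$, so $\NN(x)\subset\NN$. Call the claimed commutant $\tilde\NN$. It commutes with $\NN$ by \eqref{eq:fibre}. Since $S=1$ if $r=0$ or $l=0$, we have for $A\in\R_-$, $B\in\R_+$ and $C:=(A\ot1)S(1\ot B)S^*$
\[
	C\Om=(A\ot B)\Om,\qquad C^*\Om=S(A^*\ot B^*)\Om ,
\]
and similarly for $\tilde\NN$. Thus $\Om$ is cyclic for both algebras. Their Tomita operators extend $X:=S(X_-\ot X_+)$ and $X^*$, respectively, where $X_\pm$ is the Tomita operator of $\R_\pm$. As each of them is contained in the adjoint of the other, they equal $X$ and $X^*$. This gives the modular group, and $\tilde\NN=\NN'$ by Takesaki's theorem.
\end{proof}

The observables are the even elements. We set
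\[
	\M:=(\NN\cap\{Z_1,Z_2\}')\big|_{\Hil^{\rm ev}},\qquad
	\Hil^{\rm ev}:=\Hil_0^{\rm ev}\ot\Hil_0^{\rm ev},\qquad
	\K:=\Hil_0\ot\Hil_0^{\rm ev}.
\]
On the conformal side, consider a free Majorana field and, anticommuting with it, the Neveu--Schwarz fields of central charge $7/10$, in their unitary vacuum representation. The self-adjoint closures of the smeared fields generate a graded-local M\"obius covariant net $\F_*$, with vacuum $\Om_*$ and translations $T_*$. The modular group of $\F_*(\Rl_+)$ consists of the dilations \cite{CKL}. The even part $\A_*$ of $\F_*$ is the extension of ${\rm Vir}_{1/2}\ot{\rm Vir}_{7/10}$ by the sector of weights $(\frac12,\frac32)$. It is known as the parafermion coset $SU(3)_2/U(1)^2$ \cite{Gepner,GrS}, a fact which our proofs do not use.

For all $\kappa_1,\kappa_2>0$ we obtain the following.
\begin{itemize}
	\item $(\M,T,\Om)\cong(\A_*(\Rl_+),T_*,\Om_*)$. In particular, $(\M,T,\Om)$ is standard (Theorem~\ref{thm:main}).
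	\item In the even sector of the massive model, the vacuum is cyclic for every double cone algebra, and the algebras of light ray intervals are those of $\A_*$ (Corollary~\ref{cor:massive}).
\end{itemize}

\section{A local Fermi field on the light ray}\label{section:field}

In this section we write down a local quadratic form, show that it creates normalizable vectors when smeared along the light ray, and deduce that it defines a bounded field. The relation between locality and the form factor equations is analysed for scalar models in \cite{BC}. The building blocks of our solution are the minimal form factor of \cite{DMS} and a Sylvester determinant of the kind found in \cite{CFK}. What is new is the estimate in Proposition~\ref{prop:norm}.

Let $\Ss_0(\Rl^n)$ be the space of Schwartz functions vanishing to infinite order on all coordinate hyperplanes. Distributions will be continuous functionals on this space. They can be multiplied by functions which are smooth off the hyperplanes and whose derivatives are polynomially bounded in the variables and their inverses; we call such functions multipliers. Elements of $\Ss_\pm:=\Ss_0(\Rl)\cap H_\pm$ decrease rapidly at $0$ and $\infty$ in the corresponding closed half plane. These spaces are dense in $H_\pm$, as one sees by multiplying rational functions with $\exp(-\eps(\mp ip)^{1/2}-\eps(\mp ip)^{-1/2})$. Let $\DD$ consist of the vectors of finite particle number whose wave functions, extended by zero, lie in $\Ss_0$. It is invariant under $S$, $T$, $D$ and the fields with test functions in $\Ss_0(\Rl)$.

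\begin{definition}\label{def:local}
A sesquilinear form $A$ on $\DD$ with $Z_2AZ_2=A$ and $Z_1AZ_1=\pm A$ is called local if
\begin{align*}
	\psi(h)A&=\pm A\psi(h),&\chi(h)A&=A\chi(h)&&\text{for }h\in\Ss_-,\\
	\hat\psi(h)A&=\pm A\hat\psi(h),&\hat\chi(h)A&=A\hat\chi(h)&&\text{for }h\in\Ss_+ .
\end{align*}
\end{definition}

We need three ingredients. The first is the function
\begin{align}
	\mf(s):=\exp\Big(-\frac1\pi\int_0^\infty\log(1-st)\,\frac{dt}{1+t^2}\Big),\qquad s\in\Cl\setminus[0,\infty).
\end{align}
Put $w(x):=-\log\mf(-x)$ for $x>0$, so that $w(x)=\frac12\log x+w(1/x)$ and $w(x)\to0$ as $x\to0$. The elementary integral
\begin{align}\label{eq:poisson}
	\frac1\pi\int_0^\infty\log(1+a^2t^2)\,\frac{dt}{1+t^2}=\log(1+a),\qquad a\geq0,
\end{align}
and inspection of the cut give
\begin{align}\label{eq:e}
	\mf(s)\,\mf(-s)=\frac1{1-is}\quad({\rm Im}\,s>0),
	\qquad
	\mf(x\pm i0)=|\mf(x+i0)|\,e^{\pm i\arctan x}\quad(x>0).
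\end{align}
Note that $e^{i\arctan x}$ is a root of $\varphi(x)$. For ${\rm Re}\,s\leq0$ we have $e^{-w(|s|)}\leq|\mf(s)|\leq1$. Together with \eqref{eq:e} and $\overline{\mf(s)}=\mf(\bar s)$, this shows that $\mf^{\pm1}$ are polynomially bounded, and continue with such bounds across either side of the cut into a sector. By Cauchy's estimates, their boundary values are multipliers. Moreover $|\mf(x+i0)|\to1$ as $x\to0$, and $x^{1/2}|\mf(x+i0)|\to1$ as $x\to\infty$.

For $\bq\in(\Rl\setminus\{0\})^l$ put $E_\bq(p):=\prod_j\mf(pq_j)$, which is analytic for $p\notin\Rl$. The multiplier $E(\bp,\bq):=\prod_iE_\bq(p_i+i0)$ is unchanged when $\bp$ and $\bq$ are exchanged. Let $\by$ and $\by'$ list the moduli of the positive and the negative entries of $\bq$. Then \eqref{eq:e} gives
\begin{align}
	\frac{E_\bq(p+i0)}{E_\bq(p-i0)}&=\begin{cases}\varphi_\by(p),&p>0,\\ \varphi_{\by'}(p),&p<0,\end{cases}
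	\label{eq:jump}\\
	\varphi_\by(p)-\varphi_{\by'}(p)&=\frac{2ip\,O_\bq(-p^2)}{\prod_j(1-ip|q_j|)}
	=2ip\,O_\bq(-p^2)\,E_\bq(p+i0)E_\bq(-p-i0).
	\label{eq:difference}
\end{align}
Here $O_\bq(u):=\sum_k\sigma_{2k+1}(\bq)u^k$, and $\sigma_k$ are the elementary symmetric polynomials.

The second ingredient is a resultant. Let $d_r:=\lfloor(r-1)/2\rfloor$. For $r,l\geq1$ and generic $\bp,\bq$, write $O_\bp(u)=\sigma_1(\bp)\prod_{a=1}^{d_r}(1+U_au)$ and $O_\bq(u)=\sigma_1(\bq)\prod_{b=1}^{d_l}(1+V_bu)$, and set
\begin{align}\label{eq:R}
	R(\bp,\bq):=\sigma_1(\bp)^{d_l}\,\sigma_1(\bq)^{d_r}\prod_{a,b}(1+U_aV_b).
\end{align}
This is the resultant of $u^{d_r}O_\bp(-1/u)$ and $O_\bq(u)$, hence a polynomial, symmetric in $\bp$ and in $\bq$. We only use odd $r$ and even $l$. For $l=0$ we put $R:=1/p_1$ if $r=1$ and $R:=0$ if $r\geq3$. Adjoining the pair $p,-p$ to $\bp$ multiplies $O_\bp(u)$ by $1-p^2u$. Therefore
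\begin{align}\label{eq:recursion}
	R((p,-p,\bp),\bq)=O_\bq(-p^2)R(\bp,\bq),\qquad
	R(\bp,(q,-q,\bq))=O_\bp(-q^2)R(\bp,\bq).
\end{align}
These relations also hold for empty $\bq$, because $O_\emptyset=0$ and $R(\bp,(q_1,q_2))=(q_1+q_2)^{d_r}$.

The third ingredient is a Pfaffian. Write $\bp^k$ for $\bp$ with $p_k$ omitted. For even $r$, let $\Pf_r(\bp)$ be the Pfaffian of $(p_i-p_k)/(p_i+p_k+i0)$, and for odd $r$ let $\Pf_r(\bp):=\sum_k(-1)^{k-1}\Pf_{r-1}(\bp^k)$. Each term is a tensor product of distributions in disjoint pairs of variables. These antisymmetric distributions satisfy
\begin{align}\label{eq:Pf}
	\Pf_{r+1}(p,\bp)=\sum_{k=1}^r(-1)^{k-1}\frac{p-p_k}{p+p_k+i0}\,\Pf_{r-1}(\bp^k)+\epsilon_r\Pf_r(\bp),
\end{align}
with $\epsilon_r=1$ for even $r$ and $\epsilon_r=0$ for odd $r$. If all $p_i$ have the same sign, then $\Pf_r(\bp)=\prod_{i<k}\frac{p_i-p_k}{p_i+p_k}$ by Schur's identity.

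We now define, for odd $r$ and even $l$,
\begin{align}\label{eq:F}
	F_{r,l}(\bp,\bq):=i\,(-2\pi)^{-(r+l-1)/2}\,\Pf_r(\bp)\,\Pf_l(\bq)\,E(\bp,\bq)\,R(\bp,\bq),
\end{align}
and
\begin{align}\label{eq:A}
	A_F:=\sum_{r,l}\frac1{r!\,l!}\int F_{r,l}(\bp,\bq)\;{:}\psi_0(p_1)\cdots\psi_0(p_r){:}\ot{:}\psi_0(q_1)\cdots\psi_0(q_l){:}\;d\bp\,d\bq .
\end{align}
Between vectors of $\DD$, the Wick products are functions in $\Ss_0$ and only finitely many of them are non-zero. So $A_F$ is a form on $\DD$.

\begin{proposition}\label{prop:local}
$A_F$ is local.
\end{proposition}

\begin{proof}
Consider a Wick sum $W=\sum_r\frac1{r!}\int f_r(\bp)\,{:}\psi_0(p_1)\cdots\psi_0(p_r){:}\,d\bp$ on one Fock space, with antisymmetric kernels that vanish unless $(-1)^r=\pm1$. By Wick's theorem, $\psi_0(h_1)W\mp W\psi_0(h_2)$ is the Wick sum with kernels
\begin{align}\label{eq:wick}
	\int h_*(p)f_{r+1}(p,\bp)\,dp+\sum_{k=1}^r(-1)^{k-1}(h_1-h_2)(p_k)\,f_{r-1}(\bp^k),
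\end{align}
where $h_*(p):=h_1(-p)$ for $p>0$ and $h_*(p):=h_2(-p)$ for $p<0$. We apply this at fixed $\bq$, with $f_r$ given by \eqref{eq:F} without the factor $\Pf_l(\bq)$.

For $\psi(h)$ with $h\in\Ss_-$ we have $h_1=h_2=h$, so only the integral in \eqref{eq:wick} is present. By \eqref{eq:Pf}, its integrand is analytic and rapidly decreasing in the upper half plane. Hence it vanishes.

Now consider $\hat\psi(h)$ with $h\in\Ss_+$. In a matrix element of $A_F$, the second Wick product removes particles with momenta $\by$ from the left vector and $\by'$ from the right vector. The remaining momenta $\bz$ of that species are common to both vectors and are integrated over. By \eqref{eq:fibre}, $\hat\psi(h)$ acts as $\psi_0(\varphi_\by\varphi_\bz h)$ on the left and as $\psi_0(\varphi_{\by'}\varphi_\bz h)$ on the right. Since $\varphi_\bz h\in\Ss_+$, it suffices to show that \eqref{eq:wick} vanishes for $h_1=\varphi_\by h$ and $h_2=\varphi_{\by'}h$. For this choice, \eqref{eq:jump} gives
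\begin{align}\label{eq:flip}
	h_*(p)\,E_\bq(p+i0)=h(-p)\,E_\bq(p-i0),
\end{align}
which is analytic in the lower half plane. Insert \eqref{eq:Pf} and close the contour there. The term with $\epsilon_r$ contributes nothing, and the $k$-th term has one pole:
\begin{align*}
	\int h(-p)E_\bq(p-i0)\,R((p,\bp),\bq)\,\frac{p-p_k}{p+p_k+i0}\,dp
	=4\pi i\,p_k\,h(p_k)\,E_\bq(-p_k-i0)\,O_\bq(-p_k^2)\,R(\bp^k,\bq).
\end{align*}
Here we used \eqref{eq:recursion}. Compared with $f_{r-1}(\bp^k)$, the kernel $f_{r+1}$ carries the further factor $-\frac1{2\pi}E_\bq(p_k+i0)$. By \eqref{eq:difference}, the $k$-th term therefore equals $-(-1)^{k-1}(h_1-h_2)(p_k)f_{r-1}(\bp^k)$, and \eqref{eq:wick} vanishes.

The argument covers both parities of $r$. Exchanging the two species gives the relations for $\chi$ and $\hat\chi$.
\end{proof}

Let $\xi$ be the sequence of the functions $(r!\,l!)^{-1/2}F_{r,l}$, restricted to positive momenta. Formally, $\xi=A_F\Om$. For a function $g$ put $\hat g(P):=\int g(x)e^{ixP}dx$ and $\xi_g:=\hat g(P)\xi$.

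\begin{proposition}\label{prop:norm}
There is a constant $0<C<\infty$ such that $\|\xi_g\|=C\|g\|_2$ for all real $g\in L^2(\Rl)$.
\end{proposition}

\begin{proof}
By \eqref{eq:R}, $\xi$ is homogeneous, $D(\la)\xi=\la^{1/2}\xi$. Hence the spectral measure of $P$ in $\xi$ is a multiple of Lebesgue measure on $\Rl_+$, and it is enough to show that $|\xi|^2$ is integrable over $\{P\leq1\}$. The term $l=0$ contributes $\int_{\kappa_1}^\infty p^{-2}dp<\infty$. So let $l\geq2$, let all momenta be positive, and put
\[
	\sigma:=\sum_jq_j,\qquad\bar\sigma:=\sum_jq_j^{-1},\qquad\gamma(p):=\min\{1,\,p\sigma,\,\bar\sigma/p\}.
\]

{\em Step 1: the resultant.} The function $O_\bq(-t^2)$ vanishes whenever $\sum_j\arctan(tq_j)$ is a positive multiple of $\pi$, which happens for $d_l$ values $t>0$. Thus $V_b=\tau_b^2$ with $\tau_b>0$. Comparing leading coefficients gives $\prod_b\tau_b^2=\sigma_{l-1}(\bq)/\sigma=(\bar\sigma/\sigma)\prod_jq_j$. As $\tau O_\bp(\tau^2)\leq\prod_i(1+\tau p_i)$ for $\tau>0$,
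\begin{align}\label{eq:R1}
	0<R(\bp,\bq)=\sigma^{d_r}\prod_bO_\bp(\tau_b^2)\leq\frac{\sigma^{r/2}}{(\bar\sigma\prod_jq_j)^{1/2}}\prod_{i,b}(1+\tau_bp_i).
\end{align}
Next, $yO_\bq(y^2)=\sum_{k\ {\rm odd}}\sigma_k(\bq)y^k\leq\gamma(y)\prod_j(1+yq_j)$ for $y>0$. This follows from $\sigma_k\leq\sigma\,\sigma_{k-1}$ and, for odd $k$ and even $l$, $\sigma_k\leq\bar\sigma\,\sigma_{k+1}$. The measure $dt/\pi(1+t^2)$ on $\Rl_+$ has mass $\frac12$ and integrates $\log t$ to zero. So \eqref{eq:poisson} yields
\[
	\sum_b\log(1+\tau_bp)=\frac1\pi\int_0^\infty\log\frac{O_\bq(p^2t^2)}{\sigma}\,\frac{dt}{1+t^2}
	\leq\sum_jw(pq_j)+\frac12\log\frac{\gamma(p)}{p\sigma}.
\]
Inserting this into \eqref{eq:R1}, we find
\begin{align}\label{eq:R2}
	R(\bp,\bq)^2\leq\frac1{\bar\sigma}\,\prod_i\frac{\gamma(p_i)}{p_i}\,\prod_j\frac1{q_j}\,\prod_{i,j}e^{2w(p_iq_j)}.
\end{align}

{\em Step 2: stability.} For $0\leq\delta<\frac\pi2$, consider
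\[
	v_\delta(\te):=\frac12\log\frac{\cosh\te+\cos\delta}{\cosh\te-\cos\delta},
	\qquad
	\int v_\delta(\te)e^{ik\te}d\te=\frac{\pi\sinh((\frac\pi2-\delta)k)}{k\cosh(\frac\pi2k)},
\]
and $K(\te):=(2\pi\cosh\te)^{-1}$, whose Fourier transform is $(2\cosh\frac\pi2k)^{-1}$. We have $v_0(\te)=-\log|\tanh\frac\te2|$ and
\[
	\log|\mf(x+i0)|+w(x)=\frac1\pi\int_0^\infty\log\Big|\frac{1+xt}{1-xt}\Big|\frac{dt}{1+t^2}=(K*v_0)(\log x).
\]
With $\te_i:=\log p_i$ and $\eta_j:=-\log q_j$, it follows that $|\Pf_r\Pf_lE|^2\prod_{i,j}e^{2w(p_iq_j)}=e^{-Q}$, where
\[
	Q:=\sum_{i\neq k}v_0(\te_i-\te_k)+\sum_{j\neq k}v_0(\eta_j-\eta_k)-2\sum_{i,j}(K*v_0)(\te_i-\eta_j).
\]
We use a standard device of statistical mechanics \cite[Sect.~3.2]{Ruelle}. Replace $v_0$ in the first two sums by the smaller function $v_{\pi/4}$, and add the diagonal terms. The resulting expression is non-negative, because the Fourier transform of $v_{\pi/4}$ dominates the positive Fourier transform of $K*v_0$. Indeed, $\sinh\frac\pi4k\geq\frac\pi4k\geq\frac12\tanh\frac\pi2k$ for $k\geq0$. Hence $Q\geq-(r+l)v_{\pi/4}(0)=-(r+l)\log(1+\sqrt2)$, and \eqref{eq:R2} gives
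\begin{align}\label{eq:Fbound}
	|F_{r,l}(\bp,\bq)|^2\leq\frac{2\pi\,\nu^{r+l}}{\bar\sigma}\prod_i\frac{\gamma(p_i)}{p_i}\prod_j\frac1{q_j},
	\qquad
	\nu:=\frac{1+\sqrt2}{2\pi}.
\end{align}

{\em Step 3: summation.} On $\{P\leq1\}$ we have $\sigma\leq\Lambda:=1/\kappa_2$. Since $\int_0^\infty\gamma(p)\,dp/p=2+\log(\sigma\bar\sigma)$, integrating over $\bp$ and summing over $r$ with weight $1/r!$ produces at most $e^{2\nu}(\Lambda\bar\sigma)^\nu$. Moreover $\bar\sigma^{\nu-1}\leq q^{1-\nu}$, where $q$ is the smallest of the $q_j$. The other $q_j$ lie in $(q,\Lambda)$. So the remaining sum is bounded by a constant times
\[
	\int_0^\Lambda q^{1-\nu}\sum_{l\geq1}\frac{\nu^l\log^{l-1}(\Lambda/q)}{(l-1)!}\,\frac{dq}q
	=\nu\Lambda^\nu\int_0^\Lambda q^{-2\nu}\,dq .
\]
This is finite because $1+\sqrt2<\pi$.
\end{proof}

For a bounded interval $J=(a,b)$, let $\B(J)$ be the von Neumann algebra generated by $Z_2$, the translates by $a$ of $\hat\psi(\Ss_+)Z_1$ and $\chi(\Ss_-)$, and the translates by $b$ of $\psi(\Ss_-)Z_1$ and $\hat\chi(\Ss_+)$. Put $\F(J):=\B(J)'$. By Proposition~\ref{prop:duality}, $\Om$ is cyclic for $\B(J)$ and $\F(J)\subset\NN(a)\cap\{Z_2\}'$. Also, $\F(J)$ graded-commutes with $\NN(b)$, the grading being given by $Z_1$. Thus $\F$ is a graded-local net, covariant under $T$ and $D$. We now show that it is non-trivial.

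\begin{theorem}\label{thm:field}
For real $g\in L^2(J)$, there is a unique $\Psi(g)\in\F(J)$ with $\Psi(g)\Om=\xi_g$. It is odd and self-adjoint, and $\Psi(g)^2=C^2\|g\|_2^2$.
\end{theorem}

\begin{proof}
For positive momenta, replacing $(\bp,\bq)$ by the negatives in reversed order changes $\Pf_r\Pf_l$ by $(-1)^{(r-1)/2+l/2}$, changes $R$ by $(-1)^{(r-1)/2+l/2-1}$, and conjugates $E$. So it conjugates $F_{r,l}$, and $\langle\Om,A_F\Phi\rangle=\overline{\langle\Phi,A_F\Om\rangle}$ for $\Phi\in\DD$. For $x\in J$, the form $T(x)A_FT(x)^*$ commutes with the generators of $\B(J)$ by Proposition~\ref{prop:local}. Integrating against $g$ gives
\begin{align}\label{eq:sym}
	\langle\Om,B\xi_g\rangle=\langle\xi_g,B\Om\rangle
\end{align}
for smooth $g$ and polynomials $B$ in these generators. By Proposition~\ref{prop:norm} and density, \eqref{eq:sym} holds for all real $g\in L^2(J)$ and all $B\in\B(J)$.

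Let $e\in\B(J)$ be the projection onto $\overline{\F(J)\Om}$. Replacing $B$ by $B(1-e)$ in \eqref{eq:sym} shows $e\xi_g=\xi_g$. On $e\Hil$, the vector $\Om$ is cyclic and separating for $\F(J)$, whose commutant is $e\B(J)e$. There \eqref{eq:sym} says that $\xi_g$ is a limit of vectors $A\Om$ with $A=A^*\in\F(J)$ \cite{RvD}. We may take these $A$ odd.

Fix $B=B^*\in\B(J)$. If $A,A'$ are odd, self-adjoint and localized in disjoint subintervals of $J$, then $\langle A\Om,BA'\Om\rangle=\om(BAA')$ is purely imaginary. Hence ${\rm Re}\,\langle\xi_g,B\xi_{g'}\rangle=0$ for $g,g'$ supported in disjoint subintervals. Let $g$ be a step function, with values $g_k$ on disjoint intervals $(x_k,x_k+\eps_k)\subset J$, and let $\eta$ be the vector $\xi_{g'}$ for the indicator function $g'$ of $(0,1)$. By covariance,
\[
	\langle\xi_g,B\xi_g\rangle=\sum_kg_k^2\,\eps_k\,\langle\eta,B_k\eta\rangle,
	\qquad
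	B_k:=D(\eps_k)^*T(x_k)^*B\,T(x_k)D(\eps_k)\in\B((0,1)).
\]
As $\eps\to0$, $D(\eps)$ tends weakly to the projection onto $\Om$. So when the partition is refined, $B_k\Om\to\om(B)\Om$ weakly, uniformly in $k$. For $A\in\F((0,1))$ this implies $\langle A\Om,B_kA\Om\rangle=\langle A^*A\Om,B_k\Om\rangle\to\om(B)\|A\Om\|^2$. By approximation, the same holds with $\eta$ in place of $A\Om$. Therefore $\langle\xi_g,B\xi_g\rangle=\|\xi_g\|^2\om(B)$ for step functions, and then for all real $g\in L^2(J)$.

It follows that $\Psi(g):B\Om\mapsto B\xi_g$ is $\|\xi_g\|$ times an isometry, and it commutes with $\B(J)$. It is self-adjoint by \eqref{eq:sym}. Uniqueness and oddness hold because $\Om$ separates $\F(J)$.
\end{proof}

By uniqueness, $\Psi(g)$ is independent of $J$, linear in $g$, and covariant under $T$ and $D$.

\section{Identification of the conformal net}\label{section:identification}

The field $\Psi$ is a free Majorana field, and the interaction shows in the further fields obtained by commuting it with $I$. We determine their algebra by bounding the number of pointlike fields of each dimension.

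\subsubsection*{Pointlike fields and their number}

Let $\DD_\infty:=\bigcap_k{\rm dom}\,P^k$. This space is invariant under $\psi,\chi,\hat\psi,\hat\chi$ with test functions in $\Ss_0(\Rl)$, and $\DD$ is dense in it.

\begin{definition}
For $s\in\frac12\mathbb Z$, let $\V_s$ be the space of forms $A$ on $\DD_\infty$ such that $(1+P)^{-k}A(1+P)^{-k}$ is bounded for some $k$, $A$ is local with $Z_1AZ_1=(-1)^{2s}A$, and $D(\la)AD(\la)^*=\la^sA$. We write $A(x):=T(x)AT(x)^*$ and $\partial A:=[P,A]\in\V_{s+1}$.
\end{definition}

For $\Phi,\Phi'\in\DD_\infty$, the distribution $g\mapsto\langle\Phi,\Psi(g)\Phi'\rangle$ and its derivative are in $L^2$ by Theorem~\ref{thm:field}. So it is a continuous function, and its value at $0$ is bounded by a multiple of $\|(1+P)\Phi\|\|(1+P)\Phi'\|$. This defines a Hermitian element $\Psi\in\V_{1/2}$. The commutator with $I$ maps $\V_s$ to $\V_{s+1}$, because $0\leq I\leq P/\kappa_2$, $I$ commutes with $P$, $S$ and $\psi$, and $[I,\chi(h)]=\chi(qh)$.

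By the energy bound, $A(f):=\int f(x)A(x)dx$ is a continuous operator on $\DD_\infty$ for $A\in\V_s$ and $f\in\Ss(\Rl)$. It obeys polynomial bounds in $P$, with constants given by Schwartz seminorms of $f$ \cite{FH}. If $f$ is supported in $J$, then $A(f)$ commutes with the generators of $\B(J)$ on $\DD_\infty$, so its closure is affiliated with $\F(J)$. In particular, all these fields are mutually graded-local. Below, $[\,\cdot\,,\,\cdot\,]$ denotes the graded commutator.

\begin{lemma}\label{lemma:OPE}
Let $A\in\V_s$, $B\in\V_t$ and $z:=ix$. For large $N$, $z^NA(x)B$ is a smooth function of $x$, with Taylor series $\sum_{n<N}z^{N-n-1}A_{(n)}B$ and $A_{(n)}B\in\V_{s+t-n-1}$. Moreover,
\begin{align}\label{eq:commutator}
	[A(x),B]=2\pi\sum_{n\geq0}\frac{(i\partial_x)^n\delta(x)}{n!}\,A_{(n)}B .
\end{align}
\end{lemma}

\begin{proof}
The distributions $u(x):=\langle\Phi,A(x)B\Phi'\rangle$ and $u'(x):=(-1)^{4st}\langle\Phi,BA(x)\Phi'\rangle$ agree for $x\neq0$, and their order is bounded independently of $\Phi,\Phi'$. So $x^Nu=x^Nu'$ for some fixed $N$. Suppose that $\Phi,\Phi'$ have spectral support in $[0,\Lambda]$. Then $u$ contains only waves $e^{ikx}$ with $k\leq\Lambda$, and $u'$ only those with $k\geq-\Lambda$. Hence $x^Nu$ has spectrum in $[-\Lambda,\Lambda]$. It is therefore entire, and equals its convolution with the Fourier transform of a smooth cutoff at scale $1+\Lambda$. This bounds each derivative, locally uniformly in $x$, by $\|\Phi\|\|\Phi'\|$ times a polynomial in $\Lambda$. Summing over unit spectral intervals gives smoothness on $\DD_\infty$ and the energy bounds.

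For $|x|<\eps$, the product commutes with the generators of $\B((-\eps,\eps))$. So do its Taylor coefficients, and $\eps\to0$ shows that they are local. Their dimensions follow by scaling.

Finally, subtract from $u$ the terms $(ix+0)^{-n-1}\langle\Phi,A_{(n)}B\,\Phi'\rangle$, $n\geq0$, and the regular part of the Laurent expansion. The latter has spectrum in $[-\Lambda,\Lambda]$ by the Paley--Wiener theorem. The remainder is supported at $0$ and has spectrum in a half line, so it vanishes. The same holds for $u'$ with $ix-0$ in place of $ix+0$. Taking the difference gives \eqref{eq:commutator}.
\end{proof}

As usual \cite[Sect.~2.7]{Kac}, \eqref{eq:commutator} and the graded Jacobi identity for operators make $\bigoplus_s\V_s$ a Lie conformal superalgebra, with bracket $[A_\la B]:=\sum_{n\geq0}\frac{\la^n}{n!}A_{(n)}B$.

The next proposition makes rigorous, in our setting, the counting of operators by solutions of the form factor equations without kinematical poles \cite{CM,Koubek}. The bound is a fermionic character sum of the type studied in \cite{KKMM}.

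\begin{proposition}\label{prop:count}
With $(x)_r:=\prod_{k=1}^r(1-x^k)$, we have coefficientwise
\begin{align}\label{eq:count}
	\sum_s\dim\V_s\,x^s
	&\leq\sum_{r\geq0}\;\sum_{l\geq0\ {\rm even}}\frac{x^{(r^2+l^2-rl)/2}}{(x)_r(x)_l}\\
	&=1+x^{1/2}+2x^{3/2}+3x^2+3x^{5/2}+4x^3+6x^{7/2}+9x^4+\dots\nonumber
\end{align}
If $A\in\V_s$ and $A(f)\Om=0$ for all $f$, then $A=0$.
\end{proposition}

\begin{proof}
Let $A\in\V_s$, and suppose that $\langle\Phi,A\Phi'\rangle=0$ whenever the particle numbers of $\Phi,\Phi'\in\DD$ add up to less than $n$. The matrix elements with total particle number $n$ then agree with those of a Wick sum as in \eqref{eq:A}. Its kernels are distributions $f_{r,l}$ with $r+l=n$ and $l$ even, antisymmetric in $\bp$ and in $\bq$.

Evaluate the relations of Definition~\ref{def:local} between vectors of total particle number $n-1$. Only the integral in \eqref{eq:wick} survives. Put $W:=f_{r,l}/E$. Using \eqref{eq:flip}, we obtain
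\[
	\int h(-p_1)\,E_\bq(p_1\pm i0)\,W(\bp,\bq)\,dp_1=0,\qquad h\in\Ss_\mp .
\]
Finite sums of product functions are dense, so $h$ may depend on the other variables as well. As $E_\bq(p\pm i0)^{-1}$ is a multiplier which is analytic and polynomially bounded in the appropriate half plane, this factor can be absorbed into $h$. Thus $W$ annihilates both $\Ss_+$ and $\Ss_-$ in the variable $p_1$, and likewise in every other variable.

For each orthant, test $W$ on that orthant against $\prod_ie^{-(\log|p_i|-\zeta_i)^2}\prod_je^{-(\log|q_j|-\zeta_{r+j})^2}$. This gives entire functions of $\zeta\in\Cl^n$, of at most exponential growth when ${\rm Im}\,\zeta$ is bounded. They determine $W$, since on imaginary $\zeta$ they are, up to non-zero factors, Fourier transforms of $W$ times a Gaussian. The function $e^{-(\log p-\zeta)^2}$ lies in $\Ss_\pm$ if we take $\log p=\log|p|\pm i\pi$ for $p<0$. So the transforms $U,U'$ of two orthants that differ in the sign of the $k$-th variable, positive for $U$, satisfy
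\[
	U(\zeta)=-U'(\dots,\zeta_k-i\pi,\dots)=-U'(\dots,\zeta_k+i\pi,\dots).
\]
Hence the transform of the positive orthant determines all others, and it is $2\pi i$-periodic in each variable. By the growth bound, it is a Laurent polynomial in the $e^{\zeta_k}$. Consequently $W$ is a Laurent polynomial on the positive orthant, and this polynomial determines $f_{r,l}$.

On the positive orthant, $f_{r,l}=EW$ is a component of $A\Om$. This proves the last assertion, by induction on $n$. By the energy bound, $EW$ is square integrable over $\{P\leq1\}$. Letting one $q_j$ tend to $0$ shows that $W$ contains no negative power of $q_j$. Letting one $p_i$ tend to $\infty$, where $|E|$ behaves like $p_i^{-l/2}$, shows that $W$ has degree at most $\frac l2-1$ in $p_i$. By antisymmetry,
\[
	W=\prod_ip_i^{l/2-1}\prod_{i<k}(p_i^{-1}-p_k^{-1})\prod_{j<k}(q_j-q_k)\cdot W_0(p_1^{-1},\dots,p_r^{-1},\bq),
\]
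with a polynomial $W_0$ that is symmetric in each group of variables. Dilation covariance makes $W_0$ homogeneous of degree $s-\frac12(r^2+l^2-rl)$. The number of such polynomials is the coefficient of $x^s$ in the $(r,l)$ term of \eqref{eq:count}. Filtering $\V_s$ by $n$ completes the proof.
\end{proof}

In particular $\V_s=0$ for $s<0$, $\V_0=\Cl1$ and $\V_1=0$. For Hermitian $0\neq A\in\V_s$ with $s>0$, covariance and positivity give
\begin{align}\label{eq:positive}
	\om(A(x)A)=(A_{(2s-1)}A)\,(ix+0)^{-2s},\qquad A_{(2s-1)}A>0 .
\end{align}
We rescale $\Psi$ so that $[\Psi_\la\Psi]=1$.

\subsubsection*{The Neveu--Schwarz algebra}

We now split off the free fermion, following Goddard and Schwimmer \cite{GS}, and argue as in the L\"uscher--Mack theorem \cite{Mack}.

\begin{lemma}\label{lemma:NS}
There are Hermitian fields $G\in\V_{3/2}$ and $L\in\V_2$, having zero bracket with $\Psi$, and a number $c>0$, such that
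\begin{align}\label{eq:NS}
	[G_\la G]=2L+\tfrac c3\la^2,\qquad
	[L_\la G]=(\partial+\tfrac32\la)G,\qquad
	[L_\la L]=(\partial+2\la)L+\tfrac c{12}\la^3 .
\end{align}
The field $G$ is a real linear combination of $i[I,\Psi]$ and $i[P,\Psi]$, and $\V_{3/2}$ is spanned by $G$ and $\partial\Psi$.
\end{lemma}

\begin{proof}
The $(1,0)$ component of $I\xi$ vanishes and its $(1,2)$ component does not. So $i[I,\Psi]$ and $\partial\Psi$ are linearly independent, and they span $\V_{3/2}$. Since $\V_1=0$, the bracket of $\Psi$ with $i[I,\Psi]$ is $\alpha\la$ for some $\alpha\in\Cl$, while $[\Psi_\la\partial\Psi]=\la$. Hence $G:=i[I,\Psi]-\alpha\,\partial\Psi$ anticommutes with $\Psi$. So does $G^*-G$, which is a multiple of $\partial\Psi$ and therefore zero.

Let $\CC_s\subset\V_s$ be the fields having zero bracket with $\Psi$. They are closed under brackets, and $\CC_{1/2}=0$, $\CC_{3/2}=\Cl G$. We have $[G_\la G]=2L+\frac\beta2\la^2$ with $L\in\CC_2$, and $\beta>0$ by \eqref{eq:positive}. Equivalently,
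\[
	2G(f)^2=4\pi L(f^2)+\pi\beta\int f'(x)^2dx
\]
for real $f$, so $L$ is Hermitian.

Suppose that $L=0$. Then $\Psi'(f'):=G(f)$ extends by continuity to a bounded field $\Psi'(g)$, $g\in L^2(\Rl)$. Every $g\in L^2((a,b))$ is an $L^2$-limit of derivatives of functions in $C_c^\infty((a,\infty))$, and also of derivatives of functions in $C_c^\infty((-\infty,b))$. Hence $\Psi'(g)$ commutes with all generators of $\B((a,b))$. As for $\Psi$, we get a non-zero element $\Psi'\in\V_{1/2}$, and it lies in $\CC_{1/2}=0$. This contradiction shows $L\neq0$.

By dimensions, $[L_\la G]=X+\mu\la G$ with $X\in\CC_{5/2}$ and $\mu\in\Cl$. Skew-symmetry gives $[G_\la L]=-X+\mu(\la+\partial)G$. The Jacobi identity for three copies of $G$ reads $[L_{\la+\la'}G]=[G_\la L]+[G_{\la'}L]$, whence $X=\frac23\mu\,\partial G$. The Jacobi identity for $L,G,G$ then yields
\[
	[L_\la L]=\tfrac23\mu(\partial+2\la)L+\tfrac1{12}\mu\beta\la^3 .
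\]
By \eqref{eq:positive}, $\mu\beta>0$. We may therefore rescale $G$ by a positive number to achieve $\mu=\frac32$, and \eqref{eq:NS} follows with $c=\frac32\beta$.
\end{proof}

\begin{proposition}\label{prop:c}
We have $c=7/10$. The fields $\Psi,G,L$ have the vacuum expectation values of the fields generating $\F_*$, and $\V_{5/2}$ is spanned by $\partial^2\Psi$, $\partial G$ and $\Psi_{(-1)}L$.
\end{proposition}

\begin{proof}
Let $A$ be one of $\Psi,G,L$ and $X$ a product of these fields. By the spectrum condition and $\om(A)=0$, the functions $\om(A(x)X)$ and $\om(XA(x))$ have spectral measures on opposite open half lines. So they are determined by $\om([A(x),X])$. This recursion is also satisfied by the rational correlation functions of the universal vertex superalgebra $V^c$ defined by our brackets, evaluated at $z=ix$. Hence the vacuum expectation values are the boundary values of these functions.

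By Lemma~\ref{lemma:OPE}, each monomial $A^1_{(n_1)}\cdots A^k_{(n_k)}1$ in $\Psi,G,L$ defines an element of some $\V_s$. Its correlation functions with the generating fields are obtained by taking Taylor coefficients, exactly as in $V^c$. A linear relation between such elements thus gives a vector of $V^c$ with vanishing correlation functions, that is, a null vector. So $\dim\V_s$ is at least the rank of the Gram matrix of $V^c$ in weight $s$.

The algebra $V^c$ is the graded tensor product of the free fermion and the Neveu--Schwarz vacuum module. Their characters begin with
\[
	1+x^{1/2}+x^{3/2}+x^2+x^{5/2}+x^3+x^{7/2}+2x^4,\qquad
	1+x^{3/2}+x^2+x^{5/2}+x^3+2x^{7/2}+3x^4,
\]
so $V^c$ has dimension $10$ in weight $4$. The form on the first factor is positive definite. On the second factor it is positive definite up to weight $3$ because $c>0$, and in weight $7/2$ its determinant is $\frac13c^2(4c+21)\neq0$. In weight $4$, the Gram matrix of $L_{-4}1$, $L_{-2}^21$, $G_{-5/2}G_{-3/2}1$ is
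\[
	c\begin{pmatrix}5&3&3\\3&4+\frac c2&\frac72\\3&\frac72&2+\frac{4c}3\end{pmatrix},
	\qquad\text{with determinant}\quad\frac{c^3}{12}(10c-7)(4c+21).
\]
Unless $c=7/10$, we get $\dim\V_4\geq10$, contradicting \eqref{eq:count}. In weight $5/2$, the same argument shows that the three stated fields are independent, and $\dim\V_{5/2}\leq3$.
\end{proof}

\subsubsection*{Completeness}

Let $\DD_*$ be the space generated from $\Om$ by polynomials in $\Psi(f)$ and $G(f)$, $f\in C_c^\infty(\Rl)$. Since $L$ occurs in the anticommutator of $G$ with itself, $\DD_*$ is also invariant under $L(f)$.

\begin{lemma}\label{lemma:complete}
$\DD_*$ is dense in $\K$.
\end{lemma}

\begin{proof}
Let $\K_*\subset\K$ be the closure of $\DD_*$. As $\DD_*$ is translation invariant, it is a core for all powers of $P|_{\K_*}$. The projection onto $\K_*$ thus preserves $\DD_\infty$ and commutes there with $\Psi(f)$ and $G(f)$. It then also commutes with all fields obtained from them by Lemma~\ref{lemma:OPE}. By Lemma~\ref{lemma:NS} and Proposition~\ref{prop:c}, these include $[I,\Psi]$ and $[I,G]$. Hence $I\DD_*\subset\K_*$, and the bounded self-adjoint operator $I(1+P)^{-1}$ leaves $\K_*$ invariant. So does the projection onto its kernel $\Hil_0\ot\Om$. Applied to $\xi_f$, this projection gives $i\hat f(\kappa_1/p)/p$. Therefore $\K_*$ contains all vectors $\psi(h)\Om=\hat\psi(h)\Om$.

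Let $X$ be a monomial in $\Psi,G$ with test functions supported in $\Rl_-$, and $h\in\Ss_-$. By locality, $\psi(h)X\Om=\pm X\psi(h)\Om\in\K_*$. The vectors $X\Om$ are total in $\K_*$ by the Reeh--Schlieder argument, so $\psi(h)\K_*\subset\K_*$. By translation invariance this extends to the spaces $e^{ix\kappa_1/p}H_-$, $x\in\Rl$. Their union is dense in $L^2(\Rl)$, as the substitution $p\to1/p$ shows. So $\K_*$ is invariant under all $\psi(h)$. Using test functions in $\Rl_+$ and $h\in\Ss_+$, we see in the same way that it is invariant under all $\hat\psi(h)$.

The first invariance gives $\K_*=\Hil_0\ot\K'$ for some subspace $\K'$. By \eqref{eq:fibre}, $\{\psi(h),\hat\psi(h')\}$ is multiplication by $\int h(-p)h'(p)\varphi_\bq(p)\,dp$. So $\K'$ is invariant under multiplication by $\bq\mapsto\varphi_\bq(p)$ for every real $p$. A finite Blaschke product determines its zeros. Hence countably many of these functions separate the ordered tuples $\bq$ of all lengths, and they generate a maximal abelian algebra on $\Hil_0$. It follows that $\K'$ consists of all wave functions supported in some measurable set. For every even $l$, the $(1,l)$ component of $\xi_f$, $f\neq0$, is non-zero almost everywhere, because $R(p,\bq)=p^{d_l}$. Thus $\K'=\Hil_0^{\rm ev}$.
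\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
For all $\kappa_1,\kappa_2>0$,
\[
	\big((\NN\cap\{Z_2\}')|_\K,T,\Om\big)\cong(\F_*(\Rl_+),T_*,\Om_*),
	\qquad
	(\M,T,\Om)\cong(\A_*(\Rl_+),T_*,\Om_*).
\]
In particular, $(\M,T,\Om)$ is standard.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:c} and Lemma~\ref{lemma:complete}, there is a unitary $V$ from $\K$ onto the Hilbert space of $\F_*$ which maps $\Om$ to $\Om_*$ and intertwines the fields on $\DD_*$. It also intertwines the translations, and maps $Z_1$ to the grading.

As $G(f)$ is a combination of commutators of the bounded operator $\Psi(f)$ with $I$ and $P$, both $G(f)$ and $[P,G(f)]$ are bounded relative to $1+P$. By Nelson's commutator theorem \cite[Thm.~X.37]{RS}, $G(f)|_\K$ is essentially self-adjoint on $\DD_*$ for real $f$. So $V$ maps its closure to the corresponding self-adjoint operator of $\F_*$.

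Let $\NN_*$ be the von Neumann algebra on $\Hil$ generated by $\Psi(f)$ and the closures of $G(f)$, for real $f\in C_c^\infty(\Rl_+)$. It is contained in $\NN\cap\{Z_2\}'$ and invariant under $D$. By Lemma~\ref{lemma:complete} and the Reeh--Schlieder argument, it generates $\K$ from $\Om$. Proposition~\ref{prop:duality} and Takesaki's theorem give $\NN_*=\NN\cap\{Z_2\}'$. Likewise, $V\NN_*|_\K V^*$ is a dilation invariant subalgebra of $\F_*(\Rl_+)$ with cyclic vacuum, so it equals $\F_*(\Rl_+)$.

The second equivalence follows by taking even parts. It maps $\M\cap\M(1)'$ onto an algebra containing $\A_*((0,1))$, for which $\Om_*$ is cyclic.
\end{proof}

\section{Consequences for the massive model}\label{section:massive}

Given $m_1,m_2>0$, let $\bar P$ be multiplication by $\frac{m_1^2}{\kappa_1}\sum_ip_i+\frac{m_2^2}{\kappa_2}\sum_jq_j^{-1}$, and put $U(x,\bar x):=e^{i(xP+\bar x\bar P)}$. As in Proposition~\ref{prop:duality}, $U(a)$ maps $\M$ into itself for $a$ in the closure of the wedge $W:=\{x>0>\bar x\}$. So $(\M,U,\Om)$ is a two-dimensional Borchers triple. It is the even sector of the model with masses $m_1,m_2$ and S-matrix \eqref{eq:HSG}. For $b-a\in\overline W$, put
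\[
	\A(a,b):=U(a)\M U(a)^*\cap U(b)\M'U(b)^* .
\]

\begin{corollary}\label{cor:massive}
For all masses and all values of the resonance parameter, the light ray net $(x,y)\mapsto\A((x,0),(y,0))$ is unitarily equivalent to $\A_*$. The vacuum is cyclic in $\Hil^{\rm ev}$ for every double cone algebra $\A(a,b)$, $b-a\in W$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, the light ray net is the dual net of $\A_*$ on the real line. Being a finite index extension of ${\rm Vir}_{1/2}\ot{\rm Vir}_{7/10}$, the net $\A_*$ is completely rational and hence strongly additive \cite{KL,Longo}. So it equals its dual net. If $b-a=(x,\bar x)\in W$, then $\A(a,b)\supset\A(a,a+(x,0))$, and $\Om$ is cyclic for the latter algebra.
\end{proof}

The massive theory is thus realized on the vacuum Hilbert space of $\A_*$. Its wedge algebra and one light cone component of its momentum are those of the conformal net, and the perturbation is contained entirely in $\bar P$.

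Read in the other direction, Theorem~\ref{thm:main} provides $\A_*$ with a basis of particle states and with a large family of Longo--Witten endomorphisms \cite{LW}. If $\phi_1,\phi_2$ are inner functions on the upper half plane with $\phi_k(-t)=\overline{\phi_k(t)}$, then multiplication by $\prod_i\phi_1(1/p_i)\prod_j\phi_2(q_j)$ commutes with $S$ and $T$ and maps $\M$ into itself.

Our result does not cover the scalar sinh-Gordon S-matrix, which is among the undecided cases of \cite{BLM}. The proof of Proposition~\ref{prop:norm} depends on the product formula \eqref{eq:R} and on a strict inequality between the attraction and the repulsion of the rapidities, and we know no counterpart of either in that model.

\end{document}
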